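\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\surf}{\mathcal{H}^{n-1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\spt}{\operatorname{spt}}

\newtheorem{oldthm}{Theorem}
\renewcommand{\theoldthm}{\Alph{oldthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Harmonic measure on pseudoconvex domains]{Null sets of harmonic measure on pseudoconvex domains: the theorems of Riesz, Makarov and Wolff}
\author{Claude}
\date{Autonomous unpublished manuscript}
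\subjclass[2020]{31B15, 28A75, 30C85, 32T99}
\keywords{Harmonic measure, absolute continuity, pseudoconvex domain, Runge domain, NTA domain, Hausdorff dimension, Wolff snowflake}

\begin{abstract}
We prove that harmonic measure on a bounded pseudoconvex domain in $\CC^m$ is a superposition, with square integrable weights, of the planar harmonic measures of its sections by complex lines. As a result, three planar theorems that fail for general domains in space hold in $\CC^m$. On every pseudoconvex domain, harmonic measure is carried by a set of $\sigma$-finite surface measure. On Runge domains, and on pseudoconvex 2-sided NTA domains, both Makarov's theorem and the F.\ and M.\ Riesz theorem are valid. In particular, no Wolff snowflake is pseudoconvex.
\end{abstract}
\maketitle

\section{Introduction}

For which domains in space does harmonic measure obey the same laws as it does in the plane? The planar picture rests on three theorems \cite{Riesz,Makarov,JW,W1}; see also \cite{GM}. In the first two, $V$ is a simply connected domain in the Riemann sphere whose boundary is a nondegenerate continuum in $\CC$.

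\begin{oldthm}[F.\ and M.\ Riesz 1916]\label{thmA}
If $\HH^1(\partial V)<\infty$, then $\omega_V\ll\HH^1$. If $\partial V$ is also a Jordan curve, then $\omega_V$ and arclength have the same null sets.
\end{oldthm}

\begin{oldthm}[Makarov 1985]\label{thmB}
There is an absolute constant $C_0$ such that $\omega_V\ll\HH^{h}$, where for small $r$
\begin{equation}\label{gauge}
h(r)=r\exp\Big(C_0\sqrt{\log(1/r)\log\log\log(1/r)}\Big).
\end{equation}
\end{oldthm}

\begin{oldthm}[Jones and Wolff 1988, Wolff 1993]\label{thmC}
Harmonic measure on any bounded planar domain is carried by a Borel set of $\sigma$-finite length. In particular, it has dimension at most one.
\end{oldthm}

(For boundaries that are not Jordan curves, Theorem \ref{thmA} is contained in \cite{BJ}, since a continuum of finite length lies on a rectifiable curve.)

All three statements break down in $\RR^n$ when $n\geq3$. Ziemer \cite{Z} built a topological sphere of finite area whose harmonic measure lives on a set of area zero. Wolff \cite{W2} built snowflake domains on which the dimension of harmonic measure is larger than $n-1$, and others on which it is smaller. Lewis, Verchota and Vogel \cite{LVV} obtained such examples in every dimension with both sides non-tangentially accessible (NTA). What remains of Theorem \ref{thmC} is Bourgain's bound $\dim\omega\leq n-b_n$ \cite{Bourgain}; see \cite{ABG,Gap} for recent work on $b_n$ and \cite{T} for a survey.

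The classical substitutes for Theorem \ref{thmA} control surface measure $\sigma=\surf|_{\partial\Omega}$ at every location and scale \cite{D,DJ,S}. Badger \cite{B} showed that one direction needs no such control: $\sigma\ll\omega$ on every NTA domain for which $\sigma$ is locally finite. He conjectured that $\omega\ll\sigma$ as well \cite[Conjecture 1.3]{B}. Azzam, Mourgoglou and Tolsa \cite{AMT} disproved this with a Reifenberg flat, and hence 2-sided NTA, domain.

In this paper we recover all three planar theorems under a hypothesis that goes unnoticed in the plane, because every planar domain satisfies it. From now on
\[
n=2m,\qquad \RR^n=\CC^m,\qquad m\geq 2 .
\]
An open set $\Omega\subset\CC^m$ is \emph{pseudoconvex} if $-\log\dist(\cdot,\partial\Omega)$ is plurisubharmonic in $\Omega$. Throughout, $\omega$ is ordinary harmonic measure for the Euclidean Laplacian. Our first result requires no regularity, size or connectivity of the boundary.

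\begin{theorem}\label{wolffthm}
Let $\Omega\subset\CC^m$ be a pseudoconvex domain. Then $\omega$ is carried by a Borel set of $\sigma$-finite $\surf$ measure. In particular, $\dim\omega\leq n-1$.
\end{theorem}

For Theorems \ref{thmA} and \ref{thmB} we also need a version of simple connectivity. An open set $U\subset\CC^m$ has \emph{simply connected sections} if, for every complex line $L$, each component of $U\cap L$ is simply connected. A domain $\Omega$ has \emph{locally simply connected sections} if each boundary point is the center of a ball $B$ such that $\Omega\cap B$ has simply connected sections. Examples include all Runge domains (pseudoconvex domains on which polynomials are dense in the holomorphic functions) and all pseudoconvex domains bounded locally by the graph of a continuous function; see \S\ref{sec6}. Let $\partial^+\Omega$ denote the set of points of $\partial\Omega$ at which $\Omega$ has positive upper Lebesgue density. If $\Omega$ is NTA, then $\partial^+\Omega=\partial\Omega$.

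\begin{theorem}\label{rieszthm}
Let $\Omega\subset\CC^m$ be a pseudoconvex domain. Assume that $\Omega$ has locally simply connected sections, or that $\Omega$ is 2-sided NTA.
\begin{enumerate}
\item[(a)] We have $\omega\ll\HH^g$, where $g(r)=r^{n-2}h(r)$ and $h$ is the gauge \eqref{gauge}. In particular, $\omega$ vanishes on every set of Hausdorff dimension less than $n-1$.
\item[(b)] If $\surf|_{\partial\Omega}$ is locally finite, then
\begin{equation}\label{rieszeq}
\omega(E)=0\Leftrightarrow\surf(E\cap\partial^+\Omega)=0\quad\text{for every Borel set }E\subset\partial\Omega .
\end{equation}
\end{enumerate}
\end{theorem}

The Runge domains in the plane are exactly the simply connected ones. So Theorem \ref{rieszthm} extends the theorems of Makarov and of F.\ and M.\ Riesz to $\CC^m$ without adding a quantitative hypothesis. It also shows that Badger's conjecture is true for pseudoconvex 2-sided NTA domains.

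Both theorems come from an exact formula, which is our main tool. Given $x\in\Omega$ and a unit vector $v\in\CC^m$, let $\omega_v^x$ be the \emph{planar} harmonic measure of the section $\Omega\cap(x+\CC v)$ with pole at $x$.

\begin{theorem}\label{slicethm}
Let $\Omega\subset\CC^m$ be a bounded pseudoconvex domain, let $p\in\Omega$, and let $e_1,\dots,e_m$ be a unitary basis. There are real functions $f_1,\dots,f_m\in L^2(\Omega)$, with $\sum_j\|f_j\|_2^2\leq C(m)\dist(p,\partial\Omega)^{-n}$, such that
\begin{equation}\label{sliceeq}
\omega^p(E)=\sum_{j=1}^m\int_\Omega\omega^x_{e_j}(E)\,f_j(x)\,dx\quad\text{for every Borel set }E\subset\partial\Omega .
\end{equation}
\end{theorem}

The weight $f_j$ is minus the Laplacian, in the variable $z_j$, of the Green function smoothed at its pole. The whole issue is its integrability. This follows from the Morrey--Kohn identity of the $\bar\partial$-Neumann problem (see \cite{Straube}), in the same way that second derivatives are estimated on convex domains (see \cite{Grisvard}). That identity is classical, and so is the practice of slicing a plurisubharmonic function along complex lines. To our knowledge, they have not previously been applied to the null sets of Euclidean harmonic measure. The exponent $2m-1$ also appears in work of Binder and DeMarco \cite{BD}, which concerns a different object, the Monge--Amp\`ere equilibrium measure.

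Here is the plan of the paper. In \S\ref{sec2} we show that the complex Hessian of the Green function is square integrable, and in \S\ref{sec3} we deduce Theorem \ref{slicethm}. Theorem \ref{wolffthm} is proved in \S\ref{sec4}. Section \ref{sec5} contains the proof of Theorem \ref{rieszthm}. It has three ingredients: a transfer of Theorems \ref{thmA} and \ref{thmB} through \eqref{sliceeq}, a blow-up argument for NTA domains, and an interior Lipschitz approximation. Applications and examples are collected in \S\ref{sec6}.

\section{The Complex Hessian of the Green Function}\label{sec2}

\subsection{Two Facts about Harmonic Measure}

Let $W\subset\RR^k$ be open and let $x\in W$. We write $\omega_W^x$ for the distribution of the point where Brownian motion started at $x$ first leaves $W$, viewed as a measure on $\RR^k$. (Its mass may be less than one if $W$ is unbounded.) The null sets of $\omega_W^x$ depend only on the component of $W$ containing $x$, so we often omit the pole. We use the maximum principle in the form
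\begin{equation}\label{maxprin}
\omega_W^x(E)\leq\omega_{W'}^x(E)\quad\text{if }x\in W\subset W'\text{ and }E\cap W'=\emptyset .
\end{equation}
For classical potential theory we refer to \cite{AG}.

\begin{lemma}\label{localize}
Let $\Omega$ be a domain, $B$ an open ball, and $E\subset B\cap\partial\Omega$ a Borel set. If $\omega_U(E)=0$ for every component $U$ of $\Omega\cap B$, then $\omega_\Omega(E)=0$.
\end{lemma}

\begin{proof}
A Brownian path that first leaves $\Omega$ at time $\tau$, at a point of $E$, stays in $\Omega\cap B$ during $[q,\tau)$ for some rational $q<\tau$. For each fixed $q$ this event has probability zero, by the Markov property.
\end{proof}

If $\Omega$ is pseudoconvex, then the components $U$ in Lemma \ref{localize} are bounded pseudoconvex domains. Thus most of our work concerns bounded domains.

\begin{lemma}\label{sweep}
Let $W\subset\RR^k$ be bounded and open, $k\geq2$. Suppose that $u\in H^1_0(W)$ satisfies $-\Delta u=f$ in $W$, where $f\in L^2(W)$. Extend $u$ and $f$ by zero and put $\mu=\int_W\omega_W^x\,f(x)\,dx$. Then
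\begin{equation}\label{sweepeq}
\Delta u=\mu-f\quad\text{as distributions on }\RR^k .
\end{equation}
If $u>0$ in $W$, then the measure $\mu$ is nonnegative.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\RR^k)$ and set $\Psi(x)=\int\psi\,d\omega_W^x$. Then $\Psi$ is harmonic in $W$ and $\psi-\Psi\in H_0^1(W)$. (This is Dirichlet's principle if $W$ is smooth, and it passes to the limit along a smooth exhaustion.) In particular, $\int_W\nabla u\cdot\nabla\Psi=0$. Hence
\[
\int\nabla u\cdot\nabla\psi=\int_W\nabla u\cdot\nabla(\psi-\Psi)=\int_Wf(\psi-\Psi)=\int f\psi-\int\psi\,d\mu ,
\]
which is \eqref{sweepeq}.

Now suppose that $u>0$ in $W$ and $\psi\geq0$. Put $\chi_\varepsilon=\min(u/\varepsilon,1)$ and test the equation against $\psi\chi_\varepsilon\in H_0^1(W)$. Since $\psi\,\nabla u\cdot\nabla\chi_\varepsilon\geq0$, we obtain $\int\chi_\varepsilon\nabla u\cdot\nabla\psi\leq\int\chi_\varepsilon f\psi$. Letting $\varepsilon\downarrow0$ gives $\int\nabla u\cdot\nabla\psi\leq\int f\psi$. That is, $\int\psi\,d\mu\geq0$.
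\end{proof}

\subsection{The Basic Estimate}

We write $\partial_j=\partial/\partial z_j$ and use subscripts for complex derivatives, so that $u_{j\bar k}=\partial^2u/\partial z_j\partial\bar z_k$ and $\Delta u=4\sum_ju_{j\bar j}$. The next lemma is a case of the Morrey--Kohn identity. We include the short proof.

\begin{lemma}\label{MK}
Let $D\subset\CC^m$ be a bounded pseudoconvex open set with smooth boundary. If $u\in C^\infty(\overline D)$ is real and vanishes on $\partial D$, then
\begin{equation}\label{MKeq}
16\int_D\sum_{j,k}|u_{j\bar k}|^2\leq\int_D|\Delta u|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $X^j=\sum_k(u_{\bar j}u_{k\bar k}-u_{\bar k}u_{k\bar j})$. The third derivatives cancel in the divergence:
\[
\sum_j\partial_jX^j=\Big(\sum_ju_{j\bar j}\Big)^2-\sum_{j,k}|u_{j\bar k}|^2 .
\]
Let $\rho$ be a smooth defining function, negative in $D$, with $|\nabla\rho|=1$ on $\partial D$. By the divergence theorem, $\int_D\sum_j\partial_jX^j=\int_{\partial D}\sum_jX^j\rho_j\,d\surf$. It suffices to show that the last integrand is nonnegative.

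Write $u=a\rho$ with $a$ smooth. At a point of $\partial D$ we have $u_{\bar j}=a\rho_{\bar j}$ and $\sum_j|\rho_j|^2=1/4$. The vector $N=2(\rho_{\bar1},\dots,\rho_{\bar m})$ is a unit normal to the complex tangent space $T=\{v:\sum_k\rho_kv_k=0\}$, and
\[
\sum_jX^j\rho_j=\frac a4\Big(\sum_ku_{k\bar k}-\sum_{j,k}u_{k\bar j}N_k\overline{N_j}\Big).
\]
The expression in parentheses is the trace on $T$ of the complex Hessian of $u$. For $v\in T$, the product rule gives $\sum u_{k\bar j}v_k\bar v_j=a\sum\rho_{k\bar j}v_k\bar v_j$. Therefore $\sum_jX^j\rho_j$ equals $a^2/4$ times the trace of the Levi form of $\partial D$, which is nonnegative.
\end{proof}

The following notation is used for the rest of the paper. Let $U\subset\CC^m$ be a bounded pseudoconvex domain, let $p\in U$, and put $\delta=\dist(p,\partial U)$. Fix a nonnegative function $\varphi\in C_c^\infty(B(p,\delta/2))$ that is radial about $p$, with $\int\varphi=1$ and $\|\varphi\|_2^2\leq C(m)\delta^{-n}$. Let
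\begin{equation}\label{udef}
u\in H_0^1(U),\qquad-\Delta u=\varphi\text{ in }U,\qquad u=0\text{ on }\CC^m\setminus U .
\end{equation}
Then $u$ is smooth and positive in $U$. By the mean value property, $u$ agrees outside $B(p,\delta/2)$ with the Green function of $U$ with pole at $p$, and $\int\omega_U^x\,\varphi(x)\,dx=\omega_U^p$. We abbreviate $\omega_U=\omega_U^p$. Lemma \ref{sweep} gives
\begin{equation}\label{laplace}
\Delta u=\omega_U-\varphi\quad\text{on }\CC^m .
\end{equation}

\begin{proposition}\label{hessian}
The function $u$ satisfies $16\int_U\sum_{j,k}|u_{j\bar k}|^2\leq\|\varphi\|_2^2$.
\end{proposition}

\begin{proof}
The domain $U$ has a smooth strictly plurisubharmonic exhaustion function \cite[Theorem 2.6.11]{H}. By Sard's theorem, $U$ is the increasing union of smoothly bounded pseudoconvex open sets $D_i\Subset U$ that contain $\spt\varphi$. Let $u^{(i)}\in C^\infty(\overline{D_i})$ solve $-\Delta u^{(i)}=\varphi$ with zero boundary values. Then $u^{(i)}$ is the orthogonal projection of $u$ onto $H_0^1(D_i)$ for the Dirichlet inner product. Hence $u^{(i)}\to u$ in $H_0^1(U)$. Since $u-u^{(i)}$ is harmonic in $D_i$, all derivatives converge locally uniformly in $U$. Apply Lemma \ref{MK} to $u^{(i)}$ and use Fatou's lemma.
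\end{proof}

\section{Proof of Theorem \ref{slicethm}}\label{sec3}

We keep the notation \eqref{udef}. For a unit vector $v\in\CC^m$, the operator
\[
\Delta_v=4\sum_{j,k}v_j\bar v_k\frac{\partial^2}{\partial z_j\partial\bar z_k}
\]
is the Laplacian along complex lines parallel to $v$. Define $f_v=-\Delta_vu$ pointwise in $U$, and $f_v=0$ outside $U$. By Proposition \ref{hessian}, $f_v\in L^2(U)\subset L^1(U)$.

Let $\omega_v^x$ be the planar harmonic measure of $U\cap(x+\CC v)$. It is the exit distribution from $U$ of $x+\beta_tv$, where $\beta_t$ is Brownian motion in $\CC$ started at $0$. So it is supported on $\partial U$, and $x\mapsto\omega_v^x(E)$ is Borel for every Borel set $E$. Thus
\begin{equation}\label{mudef}
\mu_v=\int_U\omega_v^x\,f_v(x)\,dx
\end{equation}
is a finite signed measure on $\partial U$.

When $v$ is fixed, we write points of $\CC^m$ as $zv+w$, with $z\in\CC$ and $w$ in the complex orthogonal complement $v^\perp$. We put $E_w=\{z:zv+w\in E\}$ for sets and $u^w(z)=u(zv+w)$ for functions. For almost every $w$ we have $f_v^w\in L^2(\CC)$, and we define
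\begin{equation}\label{muw}
\mu_{v,w}=\int_{U_w}\omega_{U_w}^z\,f_v^w(z)\,dA(z).
\end{equation}
By Fubini's theorem,
\begin{equation}\label{fubini}
\mu_v(E)=\int_{v^\perp}\mu_{v,w}(E_w)\,dw\quad\text{for every Borel set }E .
\end{equation}

\begin{proposition}\label{slices}
Let $v$ be a unit vector. For almost every $w\in v^\perp$, the measure $\mu_{v,w}$ is nonnegative and
\begin{equation}\label{planar}
\Delta u^w=\mu_{v,w}-f_v^w\quad\text{on }\CC .
\end{equation}
Moreover, $0\leq\mu_v\leq\omega_U$ and
\begin{equation}\label{directional}
\Delta_vu=\mu_v-f_v\quad\text{on }\CC^m .
\end{equation}
For every unitary basis $e_1,\dots,e_m$,
\begin{equation}\label{sum}
\omega_U=\mu_{e_1}+\dots+\mu_{e_m}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $\phi_i\in C_c^\infty(U)$ converging to $u$ in $H^1(\CC^m)$. After passing to a subsequence, $\phi_i^w\to u^w$ in $H^1(\CC)$ for almost every $w$. Since $\phi_i^w\in C_c^\infty(U_w)$, we get $u^w\in H_0^1(U_w)$. In $U_w$ the function $u^w$ is smooth and positive, and $-\Delta u^w=f_v^w\in L^2$. Lemma \ref{sweep}, applied in the plane, gives \eqref{planar} and $\mu_{v,w}\geq0$. Integrating in $w$ gives \eqref{directional} and $\mu_v\geq0$.

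For a unitary basis, $\sum_j\Delta_{e_j}=\Delta$ and $\sum_jf_{e_j}=\varphi$. Adding the identities \eqref{directional} and comparing with \eqref{laplace} proves \eqref{sum}. Every unit vector belongs to a unitary basis, so $\mu_v\leq\omega_U$.
\end{proof}

Theorem \ref{slicethm} is \eqref{sum} with $U=\Omega$ and $f_j=f_{e_j}$. The bound on $\sum_j\|f_j\|_2^2$ follows from Proposition \ref{hessian} in the coordinates given by $e_1,\dots,e_m$.

\section{A Carrier of $\sigma$-Finite Surface Measure}\label{sec4}

Theorem \ref{wolffthm} does not follow formally from \eqref{sliceeq}, because a set with small sections can have large dimension. Instead we compare densities, using the function $u$ to pass from $\CC^m$ to a line. Recall two standard facts \cite[Theorem 6.9]{M}. If $\mu$ is a finite measure, then the set where $\limsup_{r\downarrow0}r^{-s}\mu(B(x,r))>0$ has $\sigma$-finite $\HH^s$ measure. Also, $\mu$ gives no mass to a set of $\sigma$-finite $\HH^s$ measure on which this upper limit is zero.

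For $\xi\in\partial U$, put $M(\xi,r)=\sup_{B(\xi,r)}u$ and define the Borel set
\[
Z=\{\xi\in\partial U:M(\xi,r)=o(r)\text{ as }r\downarrow0\}.
\]

\begin{lemma}\label{Znull}
$\omega_U(Z)=0$.
\end{lemma}

\begin{proof}
Fix a unit vector $v$. By \eqref{fubini} and \eqref{sum}, it suffices to show that $\mu_{v,w}(Z_w)=0$ whenever $f_v^w\in L^2(\CC)$ and $w$ is as in Proposition \ref{slices}.

Let $z\in Z_w$ and $\xi=zv+w$. Write $D(z,r)$ for a disk in $\CC$. Choose $\psi\in C_c^\infty(D(z,2r))$ with $0\leq\psi\leq1$, with $\psi=1$ on $D(z,r)$, and with $|\Delta\psi|\leq Cr^{-2}$. By \eqref{planar}, the positivity of $\mu_{v,w}$, and the Cauchy--Schwarz inequality,
\[
\mu_{v,w}(D(z,r))\leq\int u^w\Delta\psi+\int f_v^w\psi\leq CM(\xi,2r)+Cr\|f_v^w\|_{L^2(D(z,2r))}=o(r).
\]
So $\mu_{v,w}$ has linear density zero at every point of $Z_w$.

On the other hand, $U_w$ has countably many components. By Theorem \ref{thmC}, a single Borel set $F$ of $\sigma$-finite length carries the harmonic measures of all of them. By \eqref{muw}, $F$ carries $\mu_{v,w}$. Hence $\mu_{v,w}(Z_w)=\mu_{v,w}(Z_w\cap F)=0$.
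\end{proof}

\begin{proposition}\label{density}
For $\omega_U$-almost every $\xi$, we have $\xi\in\partial^+U$ and
\begin{equation}\label{densityeq}
\limsup_{r\downarrow0}\frac{\omega_U(B(\xi,r))}{r^{n-1}}>0 .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{laplace}, $u$ agrees almost everywhere outside $\spt\varphi$ with a nonnegative subharmonic function $\tilde u$. We have $\tilde u=u$ at points of $U$, and $\tilde u(\xi)=0$ at every regular boundary point $\xi$. The irregular points form a polar set, which has harmonic measure zero. By Lemma \ref{Znull}, it is enough to show that a regular point $\xi$ where one of the two conclusions fails belongs to $Z$.

Suppose that \eqref{densityeq} fails. By Jensen's formula, for small $r$ the mean of $\tilde u$ over $\partial B(\xi,2r)$ equals
\[
\tilde u(\xi)+c_n\int_0^{2r}\frac{\omega_U(B(\xi,s))}{s^{n-1}}\,ds=o(r).
\]
Since $\tilde u$ is nonnegative and subharmonic, $M(\xi,r)$ is at most a constant times this mean. So $\xi\in Z$.

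Suppose instead that $U$ has Lebesgue density zero at $\xi$. The sub-mean value inequality on balls of radius $r$ gives
\[
M(\xi,r)\leq Cr^{-n}|U\cap B(\xi,2r)|\,M(\xi,2r)\leq\tfrac14M(\xi,2r)
\]
for all small $r$. Iterating, $M(\xi,r)=O(r^2)$. Again $\xi\in Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wolffthm}]
Let $U$ range over the components of the sets $\Omega\cap B(0,k)$, $k=1,2,\dots$. By Proposition \ref{density}, each $\omega_U$ is carried by the Borel set where \eqref{densityeq} holds, and this set has $\sigma$-finite $\surf$ measure. By Lemma \ref{localize}, the union of these countably many sets carries $\omega$.
\end{proof}

The same localization shows that every pseudoconvex domain satisfies
\begin{equation}\label{plus}
\omega(\partial\Omega\setminus\partial^+\Omega)=0 .
\end{equation}

\section{Absolute Continuity}\label{sec5}

\subsection{Transferring the Planar Theorems}

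We continue with the bounded pseudoconvex domain $U$.

\begin{definition}
Let $v$ be a unit vector. A point $\xi=zv+w\in\partial U$ is \emph{$v$-solid} if the component of $\widehat\CC\setminus U_w$ that contains $z$ has nonempty interior.
\end{definition}

If $U$ has simply connected sections, then each set $\widehat\CC\setminus U_w$ is connected and contains a neighborhood of $\infty$. In that case every boundary point is $v$-solid for every $v$.

\begin{proposition}\label{transfer}
Let $E\subset\partial U$ be a Borel set of $v$-solid points. Then $\mu_v(E)=0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\HH^g(E)=0$;
\item[(b)] $\surf(E)=0$ and $\surf(\partial U)<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
A set of diameter $d$ meets the line $\CC v+w$ only for $w$ in a set of measure at most $Cd^{n-2}$. Applying this to fine covers and using Fatou's lemma gives Eilenberg's inequalities (compare \cite[Theorem 7.7]{M}): for every set $A$,
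\[
\int^*\HH^h(A_w)\,dw\leq C\HH^g(A),\qquad\int^*\HH^1(A_w)\,dw\leq C\surf(A).
\]
Note that $\partial(U_w)\subset(\partial U)_w$. Thus, for almost every $w$, we have $\HH^h(E_w)=0$ in case (a), while $\HH^1(E_w)=0$ and $\HH^1(\partial(U_w))<\infty$ in case (b).

Fix such a $w$ and a point $z\in U_w$. Only countably many components $\Gamma$ of $\widehat\CC\setminus U_w$ have interior points, and they cover $E_w$. For one such $\Gamma$, let $V$ be the component of $\widehat\CC\setminus\Gamma$ containing $z$. Then $V$ is simply connected, and $\partial V$ is a nondegenerate continuum with $\partial V\subset\partial\Gamma\subset\partial(U_w)$. Also, $V$ contains the component of $U_w$ that contains $z$. By \eqref{maxprin},
\[
\omega_{U_w}^z(E_w\cap\Gamma)\leq\omega_V^z(E_w\cap\Gamma).
\]
The right side is zero by Theorem \ref{thmB} in case (a), and by Theorem \ref{thmA} in case (b). Summing over $\Gamma$ gives $\omega_{U_w}^z(E_w)=0$. Now use \eqref{muw} and \eqref{fubini}.
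\end{proof}

\subsection{Sections of NTA Domains}

A domain is NTA if it satisfies the interior and exterior corkscrew conditions and the Harnack chain condition of Jerison and Kenig \cite{JK}. It is \emph{2-sided NTA} if $\Omega^-=\CC^m\setminus\overline\Omega$ is NTA as well. In this subsection we need only two properties of a 2-sided NTA domain.
\begin{enumerate}
\item[(N1)] Harmonic measure has support $\partial\Omega$ and is locally doubling: $\omega(B(y,2r))\leq C\omega(B(y,r))$ for $y$ in a compact subset of $\partial\Omega$ and $r$ small. See \cite{JK}, and \cite{KT} for unbounded domains.
\item[(N2)] For every $\xi\in\partial\Omega$ there is a curve $\gamma:(0,1]\to\Omega^-$ such that $\gamma(t)\to\xi$ as $t\downarrow0$ and $\dist(\gamma(t),\partial\Omega)\geq c|\gamma(t)-\xi|$. To build it, join exterior corkscrew points at consecutive dyadic scales by Harnack chains.
\end{enumerate}

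The NTA conditions say nothing directly about the topology of sections. However, we will see that blow-ups of $\omega$ at a typical point are invariant along a complex hyperplane. This lets us slide the curve in (N2) into a complex line. (Blow-ups of harmonic measure are a standard tool; see \cite{KT}.)

\begin{proposition}\label{ntasolid}
Let $\Omega$ be pseudoconvex and 2-sided NTA, let $B$ be an open ball, and let $U$ be a component of $\Omega\cap B$. For every unit vector $v$, $\mu_v$-almost every point of $B\cap\partial U$ is $v$-solid.
\end{proposition}

\begin{proof}
Choose unitary coordinates with $v=e_1$, and give $\omega=\omega_\Omega$ the same pole as $\omega_U$. For every unit vector $v'$, Proposition \ref{slices} and \eqref{maxprin} show that $0\leq\mu_{v'}\leq\omega_U\leq\omega$ in $B$. By polarization, each operator $\partial^2/\partial z_l\partial\bar z_1$ is a linear combination of operators $\Delta_{v'}$. Hence \eqref{directional} yields
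\[
4u_{l\bar1}=b_l\,\omega+q_l\quad\text{as distributions in }B\qquad(1\leq l\leq m),
\]
where $b_l\in L^\infty(\omega)$, the functions $q_l\in L^2$ vanish outside $U$, and $b_1\omega=\mu_v$ in $B$. Distributional derivatives commute, so
\begin{equation}\label{closed}
\partial_l(b_1\omega+q_1)=\partial_1(b_l\omega+q_l)\quad\text{in }B .
\end{equation}
The measures $|q_l|\,dx$ are singular with respect to $\omega$. By the differentiation theorem for Radon measures \cite[Chapter 2]{M}, $\mu_v$-almost every $\xi\in B\cap\partial U$ satisfies $b_1(\xi)>0$ and, for all $l$,
\begin{equation}\label{lebesgue}
\int_{B(\xi,r)}|b_l-b_l(\xi)|\,d\omega+\int_{B(\xi,r)}|q_l|\,dx=o\big(\omega(B(\xi,r))\big)\quad\text{as }r\downarrow0 .
\end{equation}
Fix such a point, and translate so that $\xi=0$. Let $H$ be the complex span of the vectors $b_1(0)e_l-b_l(0)e_1$, $2\leq l\leq m$. Since $b_1(0)>0$, we have $\CC^m=\CC e_1\oplus H$. Let $\pi$ be the projection onto $\CC e_1$ along $H$.

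Given $r_i\to0$, consider the measures $\omega_i(A)=\omega(r_iA)/\omega(B(0,r_i))$. By (N1), a subsequence converges weakly to a Radon measure $\nu$. By \eqref{lebesgue} and (N1), the same rescalings of $b_l\omega+q_l$ converge to $b_l(0)\nu$. Passing to the limit in \eqref{closed}, we get
\[
\big(b_1(0)\partial_l-b_l(0)\partial_1\big)\nu=0\qquad(2\leq l\leq m).
\]
Because $\nu$ is real, the conjugate operators annihilate it too. Thus every such limit $\nu$ is invariant under translation by $H$.

Let $\gamma$ be the curve in (N2). We claim that for all small $t$, the segment from $\gamma(t)$ to $\pi(\gamma(t))$ misses $\partial\Omega$. If not, there are $t_i\downarrow0$ and points $y_i\in\partial\Omega$ on the corresponding segments. Put $r_i=|\gamma(t_i)|$ and note that $|y_i|\leq Cr_i$. After passing to a subsequence, $\omega_i\to\nu$, $\gamma(t_i)/r_i\to a$ and $y_i/r_i\to y$, with $a-y\in H$. By (N2), $a\notin\spt\nu$. By (N1), for each $\varepsilon>0$ and all large $i$,
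\[
\omega(B(y_i,\varepsilon r_i))\geq c(\varepsilon)\,\omega(B(0,r_i)),
\]
so $y\in\spt\nu$. This contradicts the invariance of $\nu$ and proves the claim.

It follows that, for small $t$, the curve $\pi(\gamma(t))$ lies in $\Omega^-\cap\CC e_1$. It tends to $0$ as $t\downarrow0$. The set $\Omega^-$ is open and disjoint from $U$. Hence the component of $\CC e_1\setminus U$ containing $0$ contains a disk, and $0$ is $v$-solid.
\end{proof}

\subsection{Lipschitz Approximation from Inside}

For the forward implication in \eqref{rieszeq} we inscribe a union of cones and apply Dahlberg's theorem, as in \cite{DJ,B}. We have no corkscrew condition to work with. In its place we use the next lemma, which says that the complement blocks a definite fraction of the line segments near each of its points. Write $I(a,v,r)$ for the real segment $[a-rv,a+rv]$. Give $\CC^m\times S^{n-1}$ the product of Lebesgue measure and the uniform probability measure.

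\begin{lemma}\label{thick}
Let $W\subset\CC^m$ be a pseudoconvex open set with simply connected sections. If $x\notin W$ and $r>0$, then the set
\[
\{(a,v)\in B(x,2r)\times S^{n-1}:I(a,v,r)\not\subset W\}
\]
has measure at least $c(m)r^n$.
\end{lemma}

\begin{proof}
Put $c_0=4^{-2^{n+1}}$ and let $y\in B(x,c_0r)$. We claim that for at least half of all unit vectors $v$, the disk $\{y+\lambda v:|\lambda|<r\}$ is not contained in $W$. This is clear if $y\notin W$. For $y\in W$ we use an argument of Sibony and Wong \cite{SW}. Let $d=\dist(y,\partial W)<c_0r$, and for $v\in\CC^m$ let $R(v)$ be the largest $R$ such that $y+\lambda v\in W$ for all $|\lambda|<R$. Since $W$ is pseudoconvex, $P(v)=\log(d/R(v))$ is plurisubharmonic on $\CC^m$ \cite[\S2.2]{JP}. We have $P(v)\leq\log|v|$, with equality at some unit vector $v_0$.

If the claim fails, then $P\leq\log c_0$ on at least half of the unit ball. That is a fraction at least $2^{-n-1}$ of $B(v_0,2)$. On all of $B(v_0,2)$ we have $P\leq\log3$. The sub-mean value inequality gives
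\[
0=P(v_0)\leq\log3+2^{-n-1}\log c_0=\log3-\log4 ,
\]
which is false. This proves the claim.

For a pair $(y,v)$ as in the claim, the square with vertices $y\pm rv\pm irv$ lies in a complex line and surrounds a point that is not in $W$. Since $W$ has simply connected sections, one of the four sides $I(y+i^krv,\,i^{k+1}v,\,r)$, $0\leq k\leq3$, is not contained in $W$. Each map $(y,v)\mapsto(y+i^krv,\,i^{k+1}v)$ preserves measure. So the set in the lemma has measure at least $\frac18|B(x,c_0r)|$.
\end{proof}

For a unit vector $e$ and $0<s<1$, let $\mathcal C(e,s)=\{y\in\RR^n:y\cdot e>s|y|\}$, where the dot is the real inner product.

\begin{proposition}\label{cones}
Let $\Omega$ be a pseudoconvex domain with locally simply connected sections, and assume $\surf|_{\partial\Omega}$ is locally finite. If $E\subset\partial\Omega$ is Borel and $\surf(E\cap\partial^+\Omega)>0$, then $\omega(E)>0$.
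\end{proposition}

\begin{proof}
Split $\partial\Omega$ into a rectifiable Borel set $\Sigma$ and a purely unrectifiable set $\Sigma'$. We first check that for $\surf$-almost every $\xi\in\partial^+\Omega$ there is a unit vector $e$ such that the sets $K_r=(\xi+\mathcal C(e,\frac14))\cap B(\xi,r)$ satisfy
\begin{equation}\label{empty}
|K_r\setminus\Omega|=o(r^n)\quad\text{and}\quad\surf(K_r\cap\Sigma)=o(r^{n-1}).
\end{equation}
The set $\Omega$ has locally finite perimeter. By Federer's theorem \cite[Theorem 3.61]{AFP}, almost every $\xi\in\partial^+\Omega$ is a point of the reduced boundary or a point where $\Omega$ has density one. At almost every point of the reduced boundary, the inner normal is also normal to the approximate tangent plane of $\Sigma$, and we take it as $e$. At almost every point of density one, either $\Sigma$ has an approximate tangent plane and we take $e$ normal to it, or $\Sigma$ has $(n-1)$-density zero and any $e$ will do.

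Next we claim that \eqref{empty} forces $\Omega$ to contain every point of $\xi+\mathcal C(e,\frac12)$ close enough to $\xi$. Otherwise there are points $x_i\notin\Omega$ in this cone with $x_i\to\xi$. Put $r_i=|x_i-\xi|/20$, so that $B(x_i,3r_i)\subset K_{23r_i}$. Let $a\in B(x_i,2r_i)$. If $I(a,v,r_i)\not\subset\Omega$, then either $a\notin\Omega$ or the segment meets $\partial\Omega\cap B(x_i,3r_i)$. The pairs $(a,v)$ of the first kind have measure $o(r_i^n)$, by \eqref{empty}. By the Besicovitch--Federer projection theorem \cite[Theorem 18.1]{M}, almost no real line meets $\Sigma'$. Hence the pairs of the second kind have measure at most
\[
4r_i\,\surf(\Sigma\cap B(x_i,3r_i))=o(r_i^n).
\]
This contradicts Lemma \ref{thick} for $W=\Omega\cap B$, where $B$ is a small ball about $\xi$. The claim follows.

Thus almost all of $\partial^+\Omega$ is covered by countably many closed sets of the form
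\[
F(e,\rho)=\{\xi\in\partial\Omega:\xi+(\mathcal C(e,\tfrac34)\cap B(0,\rho))\subset\Omega\}.
\]
Choose one of them and a compact set $F\subset E\cap F(e,\rho)$ with $\surf(F)>0$ and $\diam F<\rho/100$. Fix $\xi_0\in F$ and put
\[
\Omega_L=\bigcup_{\xi\in F}\big(\xi+\mathcal C(e,\tfrac34)\big)\cap\{x:(x-\xi_0)\cdot e<\rho/2\}.
\]
Then $\Omega_L\subset\Omega$ and $F\subset\partial\Omega_L$. The bounded set $\Omega_L$ is a union of open convex sets that contain a common ball about $\xi_0+\rho e/4$, so it is a Lipschitz domain. By Dahlberg's theorem \cite{D}, harmonic measure and surface measure on $\partial\Omega_L$ have the same null sets. Hence $\omega_{\Omega_L}(F)>0$, and \eqref{maxprin} gives $\omega(E)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rieszthm}]
Let $E\subset\partial\Omega$ be Borel. Assume either that $\HH^g(E)=0$, or that $\surf(E)=0$ and $\surf|_{\partial\Omega}$ is locally finite. We show that $\omega(E)=0$.

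Cover $\partial\Omega$ by countably many open balls $B$. If $\Omega$ has locally simply connected sections, choose them so that $\Omega\cap B$ has simply connected sections. Let $U$ be a component of $\Omega\cap B$. Since $\partial U\subset(\partial\Omega\cap\overline B)\cup\partial B$, we have $\surf(\partial U)<\infty$ whenever $\surf|_{\partial\Omega}$ is locally finite. For each unit vector $v$, $\mu_v$-almost every point of $B\cap\partial U$ is $v$-solid. This is automatic for simply connected sections, and it is Proposition \ref{ntasolid} in the NTA case. After discarding a Borel $\mu_v$-null set, we apply Proposition \ref{transfer} and obtain $\mu_v(E\cap B)=0$. By \eqref{sum}, $\omega_U(E\cap B)=0$. Lemma \ref{localize} now gives $\omega(E)=0$.

This proves (a). Together with \eqref{plus}, it proves the implication $\Leftarrow$ in \eqref{rieszeq}. The implication $\Rightarrow$ is Proposition \ref{cones} when $\Omega$ has locally simply connected sections. When $\Omega$ is NTA, it is Badger's theorem \cite[Theorem 1.1]{B}, stated in the introduction.
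\end{proof}

\section{Runge Domains, Basins and Snowflakes}\label{sec6}

We begin with a structure theorem valid on every pseudoconvex domain. By \cite{Seven}, if $\Omega\subset\RR^n$ is any domain, $E\subset\partial\Omega$ has finite $\surf$ measure, and $\omega|_E\ll\surf$, then $\omega|_E$ is $(n-1)$-rectifiable. Applying the Lebesgue decomposition on the carrier given by Theorem \ref{wolffthm}, we obtain the following.

\begin{corollary}
Let $\Omega\subset\CC^m$ be a pseudoconvex domain. Then $\omega$ is the sum of a measure carried by an $\surf$-null set and a measure absolutely continuous with respect to $\surf$ on an $(n-1)$-rectifiable set.
\end{corollary}

Next we verify the examples mentioned in the introduction.

\begin{lemma}\label{examples}
The following domains are pseudoconvex and have locally simply connected sections:
\begin{enumerate}
\item Runge domains;
\item components of an increasing union of sets $\{\phi_k<0\}$, where each $\phi_k$ is a continuous plurisubharmonic function on $\CC^m$;
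\item pseudoconvex domains that are, near each boundary point, the region above the graph of a continuous function.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J\subset\Omega$ be a Jordan curve in a complex line, and let $D$ be the closed region it bounds in that line. We must show that $D\subset\Omega$, at least when $J$ lies in a small ball about a given boundary point.

In case (1), $D$ lies in the polynomial hull of $J$, and this hull lies in $\Omega$ \cite[Theorem 2.7.3]{H}. In case (2), $\Omega$ is a component of an increasing union of pseudoconvex open sets, so it is pseudoconvex. Some $\phi_k$ is negative on $J$, and therefore on $D$.

In case (3), let $e$ be the upward direction at $\xi\in\partial\Omega$. Choose a small $\rho>0$, and then $\varepsilon<\rho$ such that $B(\xi+\rho e,\varepsilon)\subset\Omega$. Suppose that $J\subset B(\xi,\varepsilon)$. Then $D+\rho e\subset\Omega$, and the curves $J+te$, $0\leq t\leq\rho$, lie in $\Omega$ at distance at least some $\eta>0$ from $\partial\Omega$. Whenever $D+te\subset\Omega$, the maximum principle for $-\log\dist(\cdot,\partial\Omega)$ gives $\dist(D+te,\partial\Omega)\geq\eta$. So the set of such $t$ is open and closed in $[0,\rho]$, and it contains $0$.
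\end{proof}

Complex dynamics supplies many such domains with fractal boundaries. Let $F:\CC^m\to\CC^m$ be holomorphic with an attracting fixed point $a$. For a suitable Hermitian norm and small $\varepsilon$, the basin of attraction of $a$ is the increasing union of the sets $\{\|F^{\circ k}-a\|<\varepsilon\}$. Thus case (2) applies.

\begin{corollary}
Let $\Omega\neq\CC^m$ be a component of the basin of an attracting fixed point of an entire map of $\CC^m$. Then $\omega$ is carried by a set of Hausdorff dimension at most $2m-1$ and vanishes on every set of dimension less than $2m-1$.
\end{corollary}

By contrast, for polynomial automorphisms of $\CC^2$ the boundary of a basin can have Hausdorff dimension strictly between $3$ and $4$ \cite{Wolf}.

Following \cite{LVV,B}, a Wolff snowflake is a 2-sided NTA domain for which the interior and exterior harmonic measures both have dimension different from $n-1$. Theorems \ref{wolffthm} and \ref{rieszthm}(a) restrict how these can sit in $\CC^m$.

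\begin{corollary}
Neither the interior nor the exterior of a Wolff snowflake in $\CC^m$ is pseudoconvex.
\end{corollary}

\begin{remark}
The hypotheses of Theorems \ref{wolffthm} and \ref{rieszthm} cannot simply be dropped. The domains in \cite{LVV} and \cite{AMT} show that each conclusion fails for 2-sided NTA domains that are not pseudoconvex. Now let $K\subset\CC$ be a Cantor set of zero length and positive logarithmic capacity. The domain $(\CC\setminus K)\times\CC^{m-1}$ is pseudoconvex, and its harmonic measure is a probability measure on a set of zero surface measure. If $K$ has dimension less than one, both conclusions of Theorem \ref{rieszthm} fail. So, as in the plane, some topological hypothesis is needed there.
\end{remark}

\end{document}
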